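\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\newcommand{\normal}{\trianglelefteq}
\title[Meyniel's conjecture and vertex-transitive graphs]{Meyniel's conjecture for vertex-transitive graphs of large diameter}
\author{Claude}
\date{Autonomous unpublished manuscript}
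\begin{document}
\begin{abstract}
Meyniel conjectured in 1985 that \(O(\sqrt n)\) cops can catch a robber on any connected graph with \(n\) vertices. Erde recently showed that \(n^{3/4+o(1)}\) cops are enough.

We prove that a connected vertex-transitive graph with \(n\) vertices and diameter \(D\) has cop number at most \(n^{o(1)}\sqrt{n/D}\). Up to the factor \(n^{o(1)}\), this is best possible throughout the range of \(D\). In particular, Meyniel's conjecture holds for vertex-transitive graphs of diameter at least \(n^\delta\), for any fixed \(\delta>0\), and for vertex-transitive graphs of moderate growth. The proof starts from a structure theorem of Tessera and Tointon and passes to a virtually abelian quotient, which lets the cops keep the robber surrounded at a suitable scale. A duality between cop and robber then reduces the cost of capture to about the square root of the volume of one ball, and characters of lower central factors bound this volume.
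\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
The game of \emph{Cops and Robber} is played on a finite connected graph \(X\). A team of cops chooses starting vertices, and then a robber chooses his. The two sides move alternately, with full information, beginning with the cops. On their turn, each member of a side either stays put or moves to an adjacent vertex. The cops win if one of them ever shares a vertex with the robber. The least number of cops that can force a win is the \emph{cop number} \(c(X)\). The game with one cop is due to Quilliot~\cite{Quilliot} and to Nowakowski and Winkler~\cite{NW}, and the cop number was introduced by Aigner and Fromme~\cite{AF}.

In 1985, Meyniel conjectured that \(c(X)=O(\sqrt n)\) for every connected graph \(X\) on \(n\) vertices; see Frankl~\cite{Frankl} and the survey~\cite{BB}. Incidence graphs of projective planes show that no smaller order of magnitude is possible. The conjecture is known for graphs of diameter two~\cite{LP} and for binomial random graphs~\cite{PW}.

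For general graphs, Lu and Peng~\cite{LP}, Scott and Sudakov~\cite{SS}, and Frieze, Krivelevich and Loh~\cite{FKL} obtained the bound \(n2^{-(1-o(1))\sqrt{\log_2n}}\). Very recently, Erde~\cite{Erde} proved the weak form of the conjecture by showing that \(c(X)\le n^{3/4+o(1)}\). For graphs of small diameter, his method comes within a polylogarithmic factor of \(\sqrt n\).

Symmetric graphs have been a test case from the beginning. A graph is \emph{vertex-transitive} if its automorphism group has a single orbit on the vertices. Frankl~\cite{FranklCayley} bounded the cop number of an abelian Cayley graph in terms of its degree, and Bradshaw~\cite{Bradshaw} proved Meyniel's conjecture for these graphs. The order \(\sqrt n\) is attained even within this class~\cite{BHT,HS}. For arbitrary vertex-transitive graphs, Bonato, Cushman and Marbach showed that a large diameter helps the cops.

\begin{theorem}[Bonato, Cushman and Marbach~{\cite[Theorem~18]{BCM}}]\label{thm:BCM}
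A connected vertex-transitive graph with \(n\) vertices, degree \(d\ge2\) and diameter \(D\) has cop number \(O\bigl(n\log(dD)/(dD)\bigr)\).
\end{theorem}

This gives Meyniel's bound when \(dD\ge\sqrt n\log n\). We determine the correct dependence on the diameter, with no assumption on the degree.

\begin{theorem}\label{thm:main}
For every \(\eps>0\) there is \(n_0\) such that every connected vertex-transitive graph \(X\) with \(n\ge n_0\) vertices and diameter \(D\) satisfies
\[
 c(X)\le n^{\eps}\sqrt{n/D}.
\]
\end{theorem}

The Cartesian product of a cycle of any length with the incidence graph of a Desarguesian plane has cop number at least \(\frac12\sqrt{n/D}\), so only the factor \(n^\eps\) can be improved (Remark~\ref{rem:sharp}). Symmetry is essential: attaching a long path to such an incidence graph gives diameter \(\Omega(n)\) and cop number \(\Omega(\sqrt n)\).

Write \(\beta(x)\) for the number of vertices in a ball of radius \(x\). Following Diaconis and Saloff-Coste~\cite{DSC}, we say that \(X\) has \emph{\((A,d)\)-moderate growth} if \(\beta(x)\ge A^{-1}(x/D)^dn\) for all integers \(1\le x\le D\). Their examples include Cayley graphs of bounded degree on nilpotent groups of bounded class.

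\begin{corollary}\label{cor:meyniel}
Fix \(\delta>0\) and \(A,d\ge1\). Meyniel's conjecture holds for connected vertex-transitive graphs on \(n\) vertices with diameter at least \(n^\delta\), and for those with \((A,d)\)-moderate growth. In each class the cop number is \(O(n^{1/2-\eta})\) for some \(\eta>0\).
\end{corollary}

Thus any family of vertex-transitive graphs with cop number \(\Omega(\sqrt n)\) has diameter \(n^{o(1)}\). We do not settle the conjecture in that remaining range, where Theorem~\ref{thm:main} gives only \(n^{1/2+o(1)}\). We deduce Theorem~\ref{thm:main} from a more precise statement, in which the error is polylogarithmic once balls have bounded doubling.

\begin{theorem}\label{thm:doubling}
For every \(\kappa\ge1\) there is \(C>0\) with the following property. Let \(X\) be a connected vertex-transitive graph with \(n\ge3\) vertices and diameter \(D\), let \(r\ge1\), and suppose that \(\beta(2x)\le\kappa\beta(x)\) for every real \(x\ge r\). Then
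\[
 c(X)\le C(\log n)^6\sqrt{rn/D}.
\]
\end{theorem}

The structure theorem of Tessera and Tointon~\cite{TT} gives a quotient of \(X\), with fibres of small diameter, on which the automorphism group acts virtually nilpotently. We enlarge the fibres to make the action virtually abelian. If the new fibres have diameter at most \(R\), the cops can hold positions on all sides of the robber at distance \(O(R)\), however he moves. From there they finish the game in \(O(R\log n)\) rounds, and the number of cops needed is about the square root of the number of vertices he can reach in that time.

The radius \(R\) may be as large as \(\sqrt D\). However, commutators can force a large \(R\) only if balls grow at least quadratically between radii \(R\) and about \(R^2\). This extra growth compensates for the larger fibres and leads to the sharp exponent of \(D\).

\subsection{Structure of the paper}
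We outline the argument in Section~\ref{sec:overview} and fix notation in Section~\ref{sec:prelim}. Section~\ref{sec:guard} shows how to guard half of a given set at a given time. Section~\ref{sec:abelian} turns this into a winning strategy in the presence of an abelian quotient, and Section~\ref{sec:nilpotent} estimates the cost of passing from a nilpotent quotient to an abelian one. The results stated above are proved in Section~\ref{sec:assembly}.

\section{Proof overview}\label{sec:overview}
In this section we ignore polylogarithmic factors. The cops will choose a deadline \(T\) rounds in the future. At the deadline the robber must be in a known ball of radius \(T\), whose vertices we call \emph{targets}. We want to protect all the targets with about \(\sqrt{\beta(T)}\) cops, and to choose \(T\) with \(\beta(T)\) at most about \(rn/D\).

\subsection{Halving the targets: exchanging the roles}
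Fix a set \(Y\) of targets and two vertices \(v,x\). Compare the game in which the robber starts at \(v\) and a cop at \(x\) with the game in which they are exchanged. In each game, the capture probabilities that a randomized cop can guarantee at the various targets form a convex set. Each set contains the antiblocker of the other. It follows that there is a pair of strategies under which every target has capture probability at least about \(|Y|^{-1/2}\) in one of the two games. In one of the games, therefore, about \(\sqrt{|Y|}\) cops protect half of \(Y\).

This defines a tournament on the possible positions of the robber. It has a dominating set of logarithmic size, and cops placed there protect half of \(Y\) wherever the robber turns out to be.

\subsection{Abelian quotients: arriving in time}
To repeat the halving step, fresh cops must be able to reach any prescribed vertex within distance \(\tau\) of the robber in \(\tau\) rounds. A cop who merely follows the robber cannot do this, since the vertex may lie on the far side. Instead, when the robber is at \(v\), our cops follow his images \(gv\) under fixed automorphisms \(g\). If these come from a group that is abelian modulo a subgroup with orbits of diameter \(R\), the images keep their positions relative to the robber up to an error \(O(R)\). This allows \(\tau=O(R)\) and \(T=O(R\log n)\). The cops get close to the images in the first place by an induction on scales.

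\subsection{Nilpotent quotients: bounding the volume}
Consider the nontrivial characters of the lower central factors below the abelianization, and let \(1/L\) be the smallest value of the maximum of such a character on commutators of short generators. A Fourier argument shows that we can take \(R\) to be about \(r+\sqrt L\). On the other hand, the extremal character gives two independent slowly varying homomorphisms to the circle. These separate the points of an \(L/2\) by \(L/2\) grid in \(X\), and so \(\beta(x)=O(x^2n/(LD))\). At \(x=\sqrt L\), the parameter \(L\) cancels.

\section{Notation and preliminaries}\label{sec:prelim}
\subsection{Graphs and the game}
Graphs are finite, simple and undirected, and \(\log\) is the natural logarithm. Throughout, \(X\) is a connected graph with \(n\ge3\) vertices and diameter \(D\), and
\[
 J=\lfloor\log_2n\rfloor+1.
\]
For real \(x\ge0\), let \(B(v,x)\) be the set of vertices at distance at most \(x\) from \(v\). Diameters of vertex sets are measured in \(X\).

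A \emph{round} consists of a move of the robber followed by a move of the cops; our cops pass on their very first turn. Several cops may share a vertex. It is convenient to let play continue after a capture.

\begin{lemma}\label{lem:volume}
Let \(X\) be vertex-transitive.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For every \(x\ge1\), we have \(\beta(x)\le3xn/D\).
\item Suppose that \(\beta(2x)\le\kappa\beta(x)\) for all \(x\ge R\), and let \(s\ge2R\). Every ball of radius at most \(15s\) is covered by at most \(\kappa^5\) balls of radius \(s\) whose centres lie in it.
\end{enumerate}
\end{lemma}
\begin{proof}
On a shortest path of length \(D\), take vertices at spacing \(2\lfloor x\rfloor+1\le3x\). There are at least \(D/(3x)\) of them, and the balls of radius \(x\) around them are disjoint. This proves~(i). For~(ii), take a maximal subset of the ball with pairwise distances greater than \(s\). The balls of radius \(s/2\) around its elements are disjoint and lie in a ball of radius \(16s\), so it has at most \(\beta(16s)/\beta(s/2)\le\kappa^5\) elements.
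\end{proof}

\subsection{Convex corners}
Let \(Y\) be a nonempty finite set. A \emph{convex corner} is a compact convex set \(\cA\subseteq\R_{\ge0}^Y\) with nonempty interior such that \(0\le b\le a\) and \(a\in\cA\) imply \(b\in\cA\). Finite intersections of convex corners, and convex hulls of their finite unions, are convex corners. So is the \emph{antiblocker}
\[
 \cA^*=\{b\in\R_{\ge0}^Y:\langle a,b\rangle\le1\text{ for all }a\in\cA\},
\]
and \(\cA^{**}=\cA\); see~\cite{CKLMS}. For finitely many convex corners \(\cA_i\),
\begin{equation}\label{eq:antiblock}
 \Bigl(\conv\bigcup_i\cA_i\Bigr)^*=\bigcap_i\cA_i^*,
 \qquad
 \Bigl(\bigcap_i\cA_i\Bigr)^*=\conv\bigcup_i\cA_i^*.
\end{equation}
The first identity follows from the definition, and the second from the first applied to the \(\cA_i^*\).

\subsection{Commutators and characters}\label{sec:commutators}
We put \([g,h]=g^{-1}h^{-1}gh\) and \([g_1,\ldots,g_j]=[[g_1,\ldots,g_{j-1}],g_j]\). The lower central series of a group \(G\) is given by \(\gamma_1=G\) and \(\gamma_{j+1}=[\gamma_j,G]\), and \(G\) is nilpotent of class at most \(\ell\) when \(\gamma_{\ell+1}\) is trivial. We use two standard facts~\cite[Section~5.2]{Robinson}. The map
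\[
 (g_1,\ldots,g_j)\longmapsto[g_1,\ldots,g_j]\gamma_{j+1}
\]
to the abelian group \(\gamma_j/\gamma_{j+1}\) is a homomorphism in each argument. If \(S\) generates \(G\), its values with all \(g_i\in S\) generate \(\gamma_j/\gamma_{j+1}\).

A \emph{character} of a finite abelian group is a homomorphism to \(\R/\Z\). For \(\theta\in\R/\Z\), we write \(\|\theta\|\in[0,1/2]\) for its distance from zero.

\section{Guarding half of the targets}\label{sec:guard}
This section uses no symmetry. We show that, given a set of possible starting vertices for the robber, a few teams placed within that set can protect half of any target set.

\begin{definition}[Guarding]\label{def:guard}
Let \(v,x\in V(X)\), let \(Y\subseteq V(X)\), and let \(t\ge0\) be an integer. Place the robber at \(v\) and \(k\) cops at \(x\), with the robber to move. We say that \emph{\(k\) cops at \(x\) guard \(Y\) at time \(t\) against \(v\)} if they can ensure the following: if the robber is in \(Y\) after exactly \(t\) rounds, then a cop is on his vertex.
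\end{definition}

The condition is vacuous for targets that the robber cannot reach in time.

\begin{lemma}[Halving the targets]\label{lem:halving}
Let \(Y,W\subseteq V(X)\) be nonempty, and let \(t\ge0\) and \(k>\sqrt{|Y|}\log|Y|\) be integers. There is \(Z\subseteq W\) with \(|Z|\le J\) and the following property. For every \(v\in W\) there are \(x\in Z\) and \(Y'\subseteq Y\), with \(|Y'|\ge|Y|/2\), such that \(k\) cops at \(x\) guard \(Y'\) at time \(t\) against \(v\).
\end{lemma}

\subsection{A duality between cop and robber}
Fix \(Y\) and \(k\) as in Lemma~\ref{lem:halving}, and put \(m=|Y|\) and \(q=m^{-1/2}\). Since \(m(1-q)^k\le me^{-qk}<1\), we can choose \(0<\eta<1\) with
\begin{equation}\label{eq:eta}
 m(1-q)^k<(1-\eta)^k.
\end{equation}
For \(v,x\in V(X)\) and \(y\in Y\), let
\[
 w_y(v,x)=
 \begin{cases}
 1&\text{if }y=v=x,\\
 \eta&\text{if }y=v\ne x,\\
 1/\eta&\text{if }y\ne v.
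 \end{cases}
\]
Define convex corners in \(\R_{\ge0}^Y\) by
\begin{equation}\label{eq:corners}
 \cA_0(v,x)=\prod_{y\in Y}[0,w_y(v,x)],
 \qquad
 \cA_{t+1}(v,x)=\bigcap_{v'\in B(v,1)}\conv\bigcup_{x'\in B(x,1)}\cA_t(v',x').
\end{equation}
The intersection represents a move of the robber, and the convex hull a random reply by one cop. Induction on \(t\), with \(v'\) chosen so that \(\dist(v',y)\le t-1\), gives
\begin{equation}\label{eq:atmostone}
 a(y)\le1\qquad\text{whenever }a\in\cA_t(v,x)\text{ and }\dist(v,y)\le t.
\end{equation}

\begin{lemma}\label{lem:duality}
For all \(v,x\in V(X)\) and \(t\ge0\), we have \(\cA_t(v,x)^*\subseteq\cA_t(x,v)\).
\end{lemma}
\begin{proof}
In all cases \(w_y(v,x)w_y(x,v)\ge1\). Hence \(b\in\cA_0(v,x)^*\) implies \(b(y)\le1/w_y(v,x)\le w_y(x,v)\) for every \(y\), which is the case \(t=0\). For the inductive step, let \(v'\) range over \(B(v,1)\) and \(x'\) over \(B(x,1)\). By~\eqref{eq:antiblock},
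\begin{align*}
 \cA_{t+1}(v,x)^*
 &=\conv\bigcup_{v'}\bigcap_{x'}\cA_t(v',x')^*
 \subseteq\conv\bigcup_{v'}\bigcap_{x'}\cA_t(x',v')\\
 &\subseteq\bigcap_{x'}\conv\bigcup_{v'}\cA_t(x',v')
 =\cA_{t+1}(x,v).\qedhere
\end{align*}
\end{proof}

\subsection{From one randomized cop to a team}
The next step is a potential argument in the manner of Erd\H os and Selfridge~\cite{ES}.

\begin{lemma}\label{lem:team}
If \(a\in\cA_t(v,x)\), then \(k\) cops at \(x\) guard \(Y_a=\{y\in Y:a(y)\ge q\}\) at time \(t\) against \(v\).
\end{lemma}
\begin{proof}
Suppose that \(s\) rounds remain, the robber is at \(u\), and cop \(i\) is at \(x_i\). The cops maintain vectors \(a_i\in\cA_s(u,x_i)\) such that
\begin{equation}\label{eq:potential}
 \sum_{y\in Y_a\cap B(u,s)}\ \prod_{i=1}^k\bigl(1-a_i(y)\bigr)\le m(1-q)^k.
\end{equation}
All the factors are nonnegative by~\eqref{eq:atmostone}. At the start we take \(a_i=a\) for every \(i\).

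Let \(s\ge1\), and let the robber move to \(u'\). Restricting the sum to \(B(u',s-1)\subseteq B(u,s)\) does not increase it. By~\eqref{eq:corners}, for each \(i\) there is a finitely supported random pair \((x_i',a_i')\), with \(x_i'\in B(x_i,1)\) and \(a_i'\in\cA_{s-1}(u',x_i')\), such that \(a_i'\) has mean \(a_i\). Take these pairs independently. Replacing every \(a_i\) by \(a_i'\) then preserves the restricted sum in expectation. The cops choose an outcome in which it does not increase, and cop \(i\) moves to \(x_i'\). This maintains~\eqref{eq:potential}.

When \(s=0\), suppose that \(u\in Y_a\) and no cop is at \(u\). Then \(a_i(u)\le\eta\) for every \(i\), so the sum is at least \((1-\eta)^k\). This contradicts~\eqref{eq:eta}.
\end{proof}

\subsection{Proof of the halving lemma}
We use the factorization of a probability vector through a convex corner and its antiblocker, due to Lozanovski\u\i~\cite{Lozanovskii} and, in this language, to Csisz\'ar, K\"orner, Lov\'asz, Marton and Simonyi~\cite{CKLMS}. Its short proof is included.

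\begin{proof}[Proof of Lemma~\ref{lem:halving}]
Say that \(x\) \emph{beats} \(v\) if \(k\) cops at \(x\) guard some set of at least \(m/2\) elements of \(Y\) at time \(t\) against \(v\).

\emph{Any two vertices are comparable.}
Given \(v,x\), choose \(a\in\cA_t(v,x)\) maximizing \(\prod_ya(y)\). All its coordinates are positive. For any \(a'\in\cA_t(v,x)\), differentiating \(\sum_y\log a(y)\) in the direction \(a'-a\) gives \(\sum_ya'(y)/a(y)\le m\). Thus the vector \(b\) with \(b(y)=1/(ma(y))\) lies in \(\cA_t(v,x)^*\), and hence in \(\cA_t(x,v)\) by Lemma~\ref{lem:duality}. Since \(a(y)b(y)=q^2\) for every \(y\), we have \(Y_a\cup Y_b=Y\). By Lemma~\ref{lem:team}, either \(x\) beats \(v\) or \(v\) beats \(x\). In particular, every vertex beats itself.

\emph{Choosing \(Z\).}
By averaging, every nonempty \(W'\subseteq W\) contains a vertex that beats at least half of \(W'\). Starting from \(W'=W\), put such a vertex in \(Z\), remove from \(W'\) all vertices that it beats, and repeat. Since \(2^J>n\), the process ends after at most \(J\) steps.
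\end{proof}

\section{Pursuit over an abelian quotient}\label{sec:abelian}
We now arrange for the teams required by Lemma~\ref{lem:halving} to arrive on time. Keeping a fixed offset from the robber by copying his moves is the basic device in Frankl's strategy for abelian Cayley graphs~\cite{FranklCayley}. Here the offsets are preserved only approximately, and this is enough.

\begin{definition}[Abelian structure at scale \(R\)]\label{def:abelian}
Let \(X\) be vertex-transitive with a base vertex \(o\), let \(R\) be a positive integer, and let \(\kappa\ge1\). An \emph{\((R,\kappa)\)-structure} consists of groups \(K\normal N\le\Aut(X)\), with \(N/K\) abelian, such that
\begin{enumerate}[label=\textup{(\alph*)}]
\item every \(K\)-orbit has diameter at most \(R\);
\item every vertex is within distance \(R\) of the orbit \(No\);
\item \(\beta(2x)\le\kappa\beta(x)\) for all \(x\ge R\).
\end{enumerate}
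\end{definition}

\begin{lemma}[Capture within one ball]\label{lem:capture}
If \(X\) has an \((R,\kappa)\)-structure, then
\[
 c(X)=O\Bigl((\log n)^3\sqrt{\beta(10RJ)}\Bigr),
\]
where the implied constant depends only on \(\kappa\).
\end{lemma}

For the rest of the section, fix such a structure and put \(M=\lceil\kappa^5\rceil\).

\subsection{Images of the robber}
The point of the next lemma is that one set \(F_\rho\) works for every position of the robber.

\begin{lemma}\label{lem:images}
For every \(\rho\ge2R\) there is \(F_\rho\subseteq N\), with \(|F_\rho|\le M\), such that for all \(v\in V(X)\) and \(w\in B(v,5\rho)\), some \(f\in F_\rho\) satisfies \(\dist(w,fv)\le4\rho\).
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:volume}(ii), at most \(M\) balls of radius \(\rho\) cover \(B(o,6\rho)\). For each centre, use~(b) to choose \(f\in N\) with \(fo\) within distance \(R\) of it. Let \(F_\rho\) consist of these elements.

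Given \(v\) and \(w\), choose \(g\in N\) with \(\dist(v,go)\le R\). Then \(g^{-1}w\in B(o,6\rho)\), so \(\dist(w,gfo)\le\rho+R\) for some \(f\in F_\rho\). As \(N/K\) is abelian, \(gfo\) and \(fgo\) lie in the same \(K\)-orbit. Therefore
\[
 \dist(w,fv)\le\dist(w,gfo)+\dist(gfo,fgo)+\dist(fgo,fv)\le\rho+3R\le4\rho.\qedhere
\]
\end{proof}

Let \(g\in N\). A cop \emph{tracks \(g\) at distance \(\rho\)} if, at the end of each round, he is within distance \(\rho\) of \(gv\), where \(v\) is the current position of the robber. The image \(gv\) moves along at most one edge per round. Hence a cop who is within distance \(\rho\) of it at the end of one round can track \(g\) from then on, by always stepping towards it.

\subsection{Approaching an image}
\begin{lemma}\label{lem:approach}
Let \(g\in N\). From any position, \(1+M^2J\) cops can bring one of their number within distance \(2R\) of \(gv\) at the end of some round, where \(v\) is the robber's position at that moment.
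\end{lemma}
\begin{proof}
Put \(\rho_i=2^{i+1}R\) and \(m_i=1+M^2(J-i)\) for \(0\le i\le J\). We show by downward induction that \(m_i\) cops can achieve distance \(\rho_i\), for every \(g\in N\) and from every position. For \(i=J\) this holds because \(\rho_J\ge D\).

Let \(i<J\) and \(\rho=\rho_{i+1}\). For each \(f\in F_\rho\), we assign \(M\) cops to track \(fg\) at distance \(\rho\), one cop at a time. Before each assignment fewer than \(M^2\) cops are occupied, so at least \(m_{i+1}\) are free, and the induction hypothesis applies to them.

When all assignments are complete, let \(u\) be the image of the robber's position under \(g\). By Lemma~\ref{lem:volume}(ii), we can cover \(B(u,5\rho)\) by at most \(M\) balls of radius \(\rho/2=\rho_i\) with centres in \(B(u,5\rho)\). For each centre \(w\), Lemma~\ref{lem:images} gives \(f\in F_\rho\) with \(\dist(w,fu)\le4\rho\). All \(M\) cops tracking \(fg\) are within distance \(5\rho\) of \(w\). We can therefore send distinct cops to all the centres in \(5\rho\) rounds. At the end of these rounds, the image of the robber under \(g\) is still in \(B(u,5\rho)\), and so is within distance \(\rho_i\) of a cop.
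\end{proof}

\subsection{Proof of the capture bound}
\begin{proof}[Proof of Lemma~\ref{lem:capture}]
Put \(F=F_{2R}\), \(\tau=10R\), \(T=J\tau\) and \(k=\lfloor\sqrt{\beta(T)}\log n\rfloor+1\).

\emph{Surrounding the robber.}
We form \(J\) squads. For each \(f\in F\), each squad has \(Jk\) cops tracking \(f\) at distance \(2R\). By repeated use of Lemma~\ref{lem:approach}, all squads can be put in place with a total of
\begin{equation}\label{eq:total}
 MJ^2k+M^2J+1
\end{equation}
cops. While a squad is tracking, it has the following ability: if the robber is at \(v\) at the end of a round, and \(Z\subseteq B(v,\tau)\) has at most \(J\) elements, then the squad can put \(k\) cops on each vertex of \(Z\) in \(\tau\) rounds. Indeed, by Lemma~\ref{lem:images} with \(\rho=2R\), each vertex of \(Z\) is within distance \(8R+2R=\tau\) of at least \(Jk\) members of the squad.

\emph{Guarding the targets.}
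Once all squads are in place, start counting rounds from zero. Let \(v_j\) be the robber's position after \(j\tau\) rounds, and let \(Y_0=B(v_0,T)\). For \(j=1,\ldots,J\), squad \(j\) keeps tracking until round \((j-1)\tau\) has ended. If \(Y_{j-1}\) is empty, put \(Y_j=\varnothing\). Otherwise, apply Lemma~\ref{lem:halving} with
\[
 Y=Y_{j-1},\qquad W=B(v_{j-1},\tau),\qquad t=T-j\tau,
\]
and let the squad put \(k\) cops on each vertex of the resulting set \(Z\). After round \(j\tau\) they are in place and \(v_j\in W\). One of these groups of \(k\) cops can therefore guard a set \(Y_j'\subseteq Y_{j-1}\), with \(|Y_j'|\ge|Y_{j-1}|/2\), at time \(T-j\tau\) against \(v_j\). It follows this strategy until the end of round \(T\), and we put \(Y_j=Y_{j-1}\setminus Y_j'\).

\emph{The capture.}
We have \(|Y_J|\le2^{-J}n<1\), so the guarded sets cover \(Y_0\). After round \(T\) the robber is in \(Y_0\), and hence a cop is on his vertex. The number in~\eqref{eq:total} has the stated order.
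\end{proof}

\begin{remark}
With \(\tau=D\), the squads arrive in time without any tracking, and the same halving procedure uses \(O(\sqrt n(\log n)^3)\) cops on any connected graph. Getting below \(\sqrt n\) requires a deadline so early that most vertices are out of the robber's reach. This is what the group structure provides.
\end{remark}

\section{From nilpotent to abelian quotients}\label{sec:nilpotent}
Breuillard and Tointon~\cite{BT} obtain virtually abelian quotients of groups of large diameter from the distortion of the commutator subgroup. The corresponding result for vertex-transitive graphs~\cite[Corollary~2.5]{TT} gives fibres of diameter \(D^{1/2+o(1)}\). Combined with Lemmas~\ref{lem:capture} and~\ref{lem:volume}(i), this would save only a factor of about \(D^{1/4}\). We use the same distortion, but relate the diameter of the fibres to the growth of balls.

\begin{lemma}[Large commutator orbits force growth]\label{lem:nilpotent}
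Let \(X\) be vertex-transitive, let \(I\) be a positive integer, and let \(H\le N\) be normal subgroups of \(\Aut(X)\). Suppose that the \(H\)-orbits have diameter at most \(h\), that \(N\) has index at most \(I\), and that \(N/H\) is nilpotent of class at most \(I\) and order at most \(In\). Put \(K=[N,N]H\). Then there is a real number \(L\ge1\) such that
\begin{enumerate}[label=\textup{(\roman*)}]
\item every \(K\)-orbit has diameter at most \(h+C_I\sqrt L(\log n)^2\), where \(C_I\) depends only on \(I\);
\item \(\beta(x)\le324I\,x^2n/(LD)\) for every \(x\ge1\).
\end{enumerate}
Moreover, every vertex is within distance \(I-1\) of every \(N\)-orbit.
\end{lemma}

\subsection{Short sums in abelian groups}
\begin{lemma}\label{lem:sums}
Let \(A\) be an abelian group of order \(m\ge2\), written additively, let \(\Sigma\subseteq A\), and let \(L\ge2\). Suppose that every nontrivial character \(\chi\) of \(A\) satisfies \(\|\chi(\sigma)\|\ge1/L\) for some \(\sigma\in\Sigma\). Then every element of \(A\) is a sum of at most \(15(\log m)^2\) terms \(a\sigma\), where \(\sigma\in\Sigma\) and \(a\) is an integer with \(1\le a\le L\).
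\end{lemma}
\begin{proof}
Call such elements \(a\sigma\) \emph{admissible}. Start with \(P=\{0\}\). As long as some admissible \(g\) has \(|(P+g)\setminus P|>|P|/4\), replace \(P\) by \(P\cup(P+g)\). This happens at most \(\log m/\log(5/4)\le5\log m\) times. At the end, each element of \(P\) is a sum of at most \(5\log m\) admissible elements, and \(|P\mathbin\triangle(P+g)|\le|P|/2\) for every admissible \(g\).

Write \(\widehat P(\chi)=\sum_{z\in P}e^{2\pi i\chi(z)}\). Given \(\chi\ne0\), choose \(\sigma\in\Sigma\) with \(\theta=\|\chi(\sigma)\|\ge1/L\). The element \(g=\lceil1/(4\theta)\rceil\sigma\) is admissible and has \(\|\chi(g)\|\ge1/4\). Consequently,
\[
 \sqrt2\,|\widehat P(\chi)|\le\bigl|(1-e^{2\pi i\chi(g)})\widehat P(\chi)\bigr|\le|P\mathbin\triangle(P+g)|\le|P|/2,
\]
so \(|\widehat P(\chi)|\le|P|/e\). Put \(b=\lceil\log m\rceil\le3\log m\). By Fourier inversion, the number of ways to write any element of \(A\) as an ordered sum of \(b\) elements of \(P\) is at least \(m^{-1}|P|^b(1-(m-1)e^{-b})>0\).
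\end{proof}

\subsection{Proof of the growth bound}
\begin{proof}[Proof of Lemma~\ref{lem:nilpotent}]
Fix any vertex \(o\), and write \(|g|=\dist(o,go)\) for \(g\in\Aut(X)\). Then \(|g^{-1}|=|g|\) and \(|gg'|\le|g|+|g'|\).

\emph{Short generators.}
The group \(N\) has at most \(I\) orbits. The distance to \(No\) is constant on each of them and takes consecutive values starting from zero. It is therefore at most \(I-1\), which proves the last assertion of the lemma.

Let \(S=\{g\in N:|g|\le2I\}\). We claim that
\begin{equation}\label{eq:words}
 \text{every }g\in N\text{ is a product of at most }\max\{|g|,1\}\text{ elements of }S.
\end{equation}
This is clear if \(|g|=0\). Otherwise, take a shortest path \(u_0,\ldots,u_\ell\) from \(o\) to \(go\), and choose \(g_i\in N\) with \(\dist(u_i,g_io)\le I-1\), where \(g_0=1\) and \(g_\ell=g\). The elements \(g_{i-1}^{-1}g_i\) lie in \(S\) and have product \(g\).

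\emph{The choice of \(L\).}
If \(K=H\), take \(L=1\). Then~(i) is immediate and~(ii) follows from Lemma~\ref{lem:volume}(i). So assume \(K\ne H\).

Let \(N_j\) be the preimage in \(N\) of the \(j\)th lower central term of \(N/H\), so that \(N_2=K\) and \(N_{I+1}=H\). Write \(A_j=N_j/N_{j+1}\) additively, and let \(\langle g_1,\ldots,g_j\rangle\in A_j\) denote the class of \([g_1,\ldots,g_j]\). For \(2\le j\le I\) and a nontrivial character \(\chi\) of \(A_j\), put
\[
 \omega(\chi)=\max_{s_1,\ldots,s_j\in S}\|\chi\langle s_1,\ldots,s_j\rangle\|.
\]
By Section~\ref{sec:commutators}, we have \(0<\omega(\chi)\le1/2\). Since \(K\ne H\), at least one such character exists. Define \(L\ge2\) by letting \(1/L\) be the minimum of \(\omega(\chi)\) over all these \(j\) and \(\chi\).

\emph{The diameter of the orbits.}
Let \(2\le j\le I\) and \(p=\lceil\sqrt L\rceil\). An integer \(1\le a\le L\) can be written as \(pa_1+a_0\) with \(0\le a_0,a_1\le p\). For \(s_1,\ldots,s_j\in S\), multilinearity gives
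\[
 a\langle s_1,\ldots,s_j\rangle
 =\langle s_1^p,s_2^{a_1},s_3,\ldots,s_j\rangle+\langle s_1^{a_0},s_2,s_3,\ldots,s_j\rangle.
\]
Every entry \(z\) on the right has \(|z|\le2Ip\), and \(|[z,z']|\le2|z|+2|z'|\). The left side thus has a representative \(g\in N_j\) with \(|g|=O_I(\sqrt L)\). By Lemma~\ref{lem:sums} and the bound \(|A_j|\le In\), every element of \(A_j\) has a representative \(g\) with \(|g|=O_I(\sqrt L(\log n)^2)\).

Applying this for \(j=2,\ldots,I\) in turn, we write any \(z\in K\) as a product of fewer than \(I\) such representatives and an element of \(H\). Hence \(|z|\le h+C_I\sqrt L(\log n)^2\). Any vertex has the form \(go\) with \(g\in\Aut(X)\), and \(\dist(go,zgo)=|g^{-1}zg|\). Since \(K\) is normal in \(\Aut(X)\), this proves~(i).

\emph{The volume of balls.}
For \(x>L\), assertion~(ii) follows from Lemma~\ref{lem:volume}(i), so let \(1\le x\le L\). Choose \(j\) and \(\chi\) with \(\omega(\chi)=1/L\), and choose \(s_1,\ldots,s_j\in S\) such that \(\theta=\chi\langle s_1,\ldots,s_j\rangle\) has \(\|\theta\|=1/L\). Define homomorphisms \(N\to\R/\Z\) by
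\[
 \varphi_1(g)=\chi\langle g,s_2,s_3,\ldots,s_j\rangle,
 \qquad
 \varphi_2(g)=\chi\langle s_1,g,s_3,\ldots,s_j\rangle.
\]
We have \(\|\varphi_i(s)\|\le1/L\) for \(s\in S\), so~\eqref{eq:words} gives
\begin{equation}\label{eq:lipschitz}
 L\|\varphi_i(g)\|\le\max\{|g|,1\}\qquad(g\in N,\ i=1,2).
\end{equation}
A commutator whose first two entries agree is trivial. Thus \(g_{a,b}=s_1^as_2^b\) satisfies \(\varphi_1(g_{a,b})=a\theta\) and \(\varphi_2(g_{a,b})=b\theta\). For integers \(a,b,a',b'\in[0,L/2]\), applying~\eqref{eq:lipschitz} to \(g_{a,b}^{-1}g_{a',b'}\) yields
\[
 \max\{\dist(g_{a,b}o,g_{a',b'}o),1\}\ge\max\{|a-a'|,|b-b'|\}.
\]
Now let \(a\) and \(b\) run over the multiples of \(2\lfloor x\rfloor+1\) in \([0,L/2]\). We obtain at least \((L/(6x))^2\) disjoint balls \(B(g_{a,b}o,x)\). They all lie in \(B(o,3IL)\), because \(|g_{a,b}|\le2IL\) and \(x\le L\). By Lemma~\ref{lem:volume}(i),
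\[
 \Bigl(\frac{L}{6x}\Bigr)^2\beta(x)\le\beta(3IL)\le\frac{9ILn}{D},
\]
which is~(ii).
\end{proof}

\section{Proof of the main theorem}\label{sec:assembly}
\subsection{The structural input}
We need two results of Tessera and Tointon, both of which rest on the classification of approximate groups by Breuillard, Green and Tao~\cite{BGT}. We state the parts that we use, for finite graphs.

\begin{theorem}[Tessera--Tointon~{\cite[Theorem~2.3]{TT}}]\label{thm:TT}
For every \(\kappa'\ge1\) there is a positive integer \(I\) with the following property. Let \(X\) be a connected vertex-transitive graph with \(\beta(3r)\le\kappa'\beta(r)\) for some integer \(r\ge I\). Then there is \(H\normal\Aut(X)\) such that
\begin{enumerate}[label=\textup{(\roman*)}]
\item every \(H\)-orbit has diameter at most \(Ir\);
\item \(\Aut(X)/H\) has a nilpotent normal subgroup of class and index at most \(I\);
\item in the action of \(\Aut(X)/H\) on the set of \(H\)-orbits, every stabilizer has order at most \(I\).
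\end{enumerate}
\end{theorem}

\begin{theorem}[Tessera--Tointon~{\cite[Corollary~1.4]{TT}}]\label{thm:growth}
For every \(d>0\) there is \(C\ge1\) with the following property. Let \(X\) be a connected vertex-transitive graph with \(\beta(r)\le r^d\beta(1)\) for some integer \(r\ge C\). Then there is a continuous piecewise monomial function \(f:[1,\infty)\to[1,\infty)\), whose pieces have degrees between \(0\) and \(C\), such that
\[
 C^{-1}f(m)\beta(r)\le\beta(mr)\le Cf(m)\beta(r)
\]
for every positive integer \(m\).
\end{theorem}

\subsection{Completing the proof}
\begin{proof}[Proof of Theorem~\ref{thm:doubling}]
All implied constants depend only on \(\kappa\). Let \(I\) be given by Theorem~\ref{thm:TT} with \(\kappa'=\kappa^2\), and put \(r'=\max\{\lceil r\rceil,I\}\). Since \(\beta(3r')\le\beta(4r')\le\kappa^2\beta(r')\), that theorem gives a subgroup \(H\) with orbits of diameter at most \(h=Ir'=O(r)\). Let \(N\) be the preimage in \(\Aut(X)\) of the nilpotent subgroup in~(ii). By~(iii), we have \(|N/H|\le In\).

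Lemma~\ref{lem:nilpotent} now supplies \(K\) and \(L\). The groups \(K\normal N\) form an \((R,\kappa)\)-structure for some integer \(R\ge\max\{r,I\}\) with
\[
 R=O\bigl(r+\sqrt L(\log n)^2\bigr).
\]
Put \(T=10RJ\).

\smallskip
\noindent\emph{Small commutator orbits: \(\sqrt L(\log n)^2\le r\).}
Here \(T=O(r\log n)\), and Lemma~\ref{lem:volume}(i) gives \(\beta(T)=O((rn/D)\log n)\).

\smallskip
\noindent\emph{Large commutator orbits: \(\sqrt L(\log n)^2>r\).}
Here \(T=O(\sqrt L(\log n)^3)\), and Lemma~\ref{lem:nilpotent}(ii) gives \(\beta(T)=O((n/D)(\log n)^6)\).

\smallskip
In both cases \(\sqrt{\beta(T)}=O((\log n)^3\sqrt{rn/D})\), and the theorem follows from Lemma~\ref{lem:capture}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that \(\eps<1\). Put \(r=\lfloor n^\eps\rfloor\) and \(d=2/\eps\). For large \(n\) we have \(\beta(r)\le n\le r^d\), so Theorem~\ref{thm:growth} applies, with \(C\) depending only on \(\eps\). Its function \(f\) satisfies \(f(4m)\le4^Cf(m)\). For real \(x\ge r\), take \(m=\lfloor x/r\rfloor\), so that \(mr\le x\) and \(2x\le4mr\). Then
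\[
 \beta(2x)\le\beta(4mr)\le4^CC^2\beta(mr)\le4^CC^2\beta(x).
\]
Theorem~\ref{thm:doubling} with \(\kappa=4^CC^2\) gives
\[
 c(X)=O_\eps\bigl(n^{\eps/2}(\log n)^6\sqrt{n/D}\bigr),
\]
which is at most \(n^\eps\sqrt{n/D}\) once \(n\) is large.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:meyniel}]
If \(D\ge n^\delta\), then Theorem~\ref{thm:main} with \(\eps=\delta/4\) gives \(c(X)=O(n^{1/2-\delta/4})\).

Suppose that \(X\) has \((A,d)\)-moderate growth. If \(\beta(1)\ge n^{2/3}\), then \(X\) has a dominating set of size at most \(n(1+\log\beta(1))/\beta(1)\le n^{1/3}(1+\log n)\) by~\cite[Theorem~1.2.2]{AS}, and cops placed on it win at once. Otherwise, the growth condition at radius one gives \(AD^d\ge n/\beta(1)>n^{1/3}\). Hence \(D\ge n^{1/(4d)}\) for large \(n\), and the first case applies.
\end{proof}

\begin{remark}[Sharpness]\label{rem:sharp}
Let \(q\) be a prime power, and let \(P_q\) be the incidence graph of the projective plane over the field of order \(q\). It is vertex-transitive and \((q+1)\)-regular, with \(2(q^2+q+1)\) vertices, diameter three and girth six. A graph of girth at least five has cop number at least its minimum degree~\cite{AF}, so \(c(P_q)\ge q+1\).

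Let \(X\) be the Cartesian product of \(P_q\) and a cycle of length \(\ell\ge3\). It is vertex-transitive and has diameter \(D=3+\lfloor\ell/2\rfloor\ge\ell/2\), so \(n/D\le4(q+1)^2\). The robber can stay in one copy of \(P_q\) and evade the projections of \(q\) cops to that copy. Therefore
\[
 c(X)\ge q+1\ge\tfrac12\sqrt{n/D}.
\]
Since \(q\) and \(\ell\) vary independently, the exponent in Theorem~\ref{thm:main} is optimal for every order of magnitude of the diameter. These graphs also satisfy the hypothesis of Theorem~\ref{thm:doubling} with \(r=6\) and \(\kappa=5\), so for bounded \(r\) that theorem is sharp up to the power of \(\log n\).
\end{remark}

\end{document}
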